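\documentclass[11pt,twoside]{article}

\usepackage{latexsym,amssymb,amsfonts,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{claim}[1][]{\smallskip\noindent\emph{#1}\ }{\smallskip}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\renewcommand{\epsilon}{\varepsilon}

\title{Transversality Properties of Elliptic Operators on $\R^n$}
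\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that, outside a set of infinite codimension, the kernel of an elliptic operator depends on the lower order terms in the same way as the kernel of a matrix depends on its entries. This holds for every real elliptic system, between weighted spaces on $\R^n$ or on a closed manifold, and needs no unique continuation hypothesis. For $n\ge3$ it also holds within the class of symmetric operators, which is Arnold's transversality conjecture for lower order terms, and for the Weyl--Dirac operator when only the magnetic potential may vary. In particular the potentials on $\R^3$ which produce $k$ zero modes have codimension $k^2$ for every $k$; this was known for $k\le2$.
\end{abstract}

\section{Introduction}

An elliptic operator on $\R^n$ with asymptotically homogeneous coefficients is Fredholm between suitable weighted spaces, and rapidly decaying lower order terms do not change its index. They do change its kernel, and this paper describes how. The results are of the following kinds.
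\begin{itemize}
\item The set on which the kernel has a given dimension has the codimension predicted by linear algebra.
\item The same is true for symmetric operators.
\item Elements of the kernel generically have the unique continuation property.
\item Magnetic potentials with a given number of zero modes have the predicted codimension.
\end{itemize}

\bigskip

Let $L$ be an elliptic system of order $m\ge1$ with smooth real coefficients on a manifold $M$ of dimension $n\ge2$, and let $L^t$ be its formal transpose. We work in one of two settings.

\smallskip

(a) $M=\R^n$ and $L$ is \emph{admissible} in the sense of Elton \cite{E1}. Thus $L$ is uniformly elliptic and, for $\abs x\ge1$, the coefficient of $\partial^\alpha$ is a function homogeneous of degree $\abs\alpha-m$ plus a remainder $q_\alpha$ with
\begin{equation}\label{rem}
\partial^\gamma q_\alpha(x)=o\bigl(\abs x^{\abs\alpha-m-\abs\gamma}\bigr)\quad\text{for all $\gamma$.}
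\end{equation}
Put $\Lambda=(1+\abs x^2)^{1/2}$. For integers $s\ge0$ let $H^s_\beta$ be the completion of $C^\infty_0$ in the norm $\sum_{\abs\alpha\le s}\norm{\Lambda^{\beta+\abs\alpha}\partial^\alpha u}_{L^2}$, and let $H^{-s}_{-\beta}$ be its dual. We use the following facts from \cite[Theorems 1.3--1.6 and Section 4]{E1}. There is a discrete set $\Gamma\subset\R$, determined by the homogeneous parts of the coefficients, such that
\[
L:H^{s+m}_{\beta-m}\to H^s_\beta\quad\text{and}\quad L^t:H^{s+m}_{-\beta}\to H^s_{m-\beta}
\]
are Fredholm for all $s\in\Z$ whenever $\beta+n/2\notin\Gamma$. Their indices do not depend on $s$, elliptic regularity holds in these scales, and the kernel of each is the annihilator of the range of the other. We fix such a $\beta$, and let $\cV$ be the space of real operators $\sum_{\abs\alpha<m}q_\alpha\partial^\alpha$ whose smooth coefficients satisfy \eqref{rem}.

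\smallskip

(b) $M$ is closed and connected, $L$ acts between Sobolev spaces of sections of real vector bundles, and $\cV$ consists of all smooth operators of order less than $m$.

\smallskip

In both settings $\cV$ is a separable Fr\'echet space, and the Fredholm theory applies to $L_V=L+V$ for each $V\in\cV$. By the \emph{symmetric case} we mean that $L=L^t$, that $\beta=m/2$ in setting (a), and that $\cV$ is replaced by its subspace of symmetric operators. Set
\[
Z_k=\{V\in\cV\mid\dim\Ker L_V=k\}.
\]

\begin{defn}\label{defreg}
We call $V$ \emph{regular} if every bilinear form on $\Ker L_V\times\Ker L_V^t$ can be written as $(Wu,v)$ for some $W\in\cV$. In the symmetric case this is required of symmetric forms only.
\end{defn}

This condition is known as Petri's condition or, in the symmetric case, as the strong Arnold hypothesis. It can fail. For $\Delta+1$ on the torus $(\R/2\pi\Z)^n$ it is violated by the relation $\cos^2x_1+\sin^2x_1=\cos^2x_2+\sin^2x_2$. The question is how often it fails.

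\begin{defn}
A subset of $\cV$ has \emph{infinite codimension} if, for every $N\in\N$, it can be covered by countably many submanifolds of codimension $N$.
\end{defn}

\begin{thm}\label{main1}
Suppose $n\ge2$, or $n\ge3$ in the symmetric case. The set $\Sigma$ of those $V\in\cV$ which are not regular is closed and has infinite codimension. Each non-empty set $Z_k\setminus\Sigma$ is a submanifold of codimension $k(k-\Index L)$, or of codimension $k(k+1)/2$ in the symmetric case.
\end{thm}

Elliptic operators with smooth coefficients can have compactly supported solutions \cite{P}. The proof of Theorem \ref{main1} shows that this is also exceptional.

\begin{thm}\label{main2}
The set of $V\in\cV$ for which a non-zero element of $\Ker L_V$ or $\Ker L_V^t$ vanishes on a non-empty open set has infinite codimension.
\end{thm}

The method works for much smaller classes of perturbations. Let $\gamma_1,\dots,\gamma_n$ be Hermitian matrices giving an irreducible representation of the relations $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$. Write $\gamma(\xi)=\sum_a\xi_a\gamma_a$ and consider the Weyl--Dirac operator
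\[
D_A=-i\sum_{a=1}^n\gamma_a\partial_a-\gamma(A).
\]
The potential $A$ is taken from the Banach space $\mathcal M$ of continuous real vector fields on $\R^n$ with $A=o(\abs x^{-1})$, normed by $\sup\Lambda\abs A$. A \emph{zero mode} is an $L^2$ solution of $D_A\psi=0$. For this operator $Z_k$ denotes the set of potentials whose zero modes form a space of complex dimension $k$.

\begin{thm}\label{main3}
Suppose $n\ge3$. Let $\cV$ be $\mathcal M$, or any separable Fr\'echet space which contains $C^\infty_0$ and embeds continuously in $\mathcal M$. There is a closed set $\Sigma\subset\cV$ of infinite codimension such that each non-empty set $Z_k\setminus\Sigma$ is a submanifold, of codimension $k^2$ if $n$ is odd and $k^2/2$ if $n$ is even. When $n=3$ and $\cV=\mathcal M$, the set $Z_k\setminus\Sigma$ is non-empty for every $k\ge1$.
\end{thm}

\begin{thm}\label{main4}
Let $M$ be a closed connected Riemannian spin$^c$ manifold of dimension $n\ge3$. Outside a closed set of infinite codimension, the smooth spin$^c$ connections whose Dirac operator has a $k$-dimensional kernel form a (possibly empty) submanifold. Its codimension is $k^2$ if $n$ is odd and $2k_+k_-$ if $n$ is even, where $k_\pm$ are the dimensions of the chiral parts of the kernel.
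\end{thm}

A set of infinite codimension is not seen by generic families with finitely many parameters.

\begin{cor}\label{families}
Let $\mathcal T$ be a manifold of dimension $d<\infty$. In each of Theorems \ref{main1}, \ref{main3} and \ref{main4}, a residual set of smooth maps $\mathcal T\to\cV$ avoids $\Sigma$ and is transverse to every $Z_k$. In particular:
\begin{itemize}
\item[\emph{(i)}] In a generic $d$-parameter family of potentials in $\mathcal M$ on $\R^3$ there are never more than $\sqrt d$ independent zero modes. Each multiplicity $k\le\sqrt d$ occurs for a non-empty open set of families.
\item[\emph{(ii)}] For a generic family $V_t$ in the symmetric case of setting \emph{(b)}, with $n\ge3$, the pairs $(t,\lambda)$ for which $\lambda$ is an eigenvalue of $L+V_t$ of multiplicity $k$ form a (possibly empty) submanifold of $\mathcal T\times\R$ of codimension $k(k+1)/2$.
\end{itemize}
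\end{cor}

\bigskip

Section \ref{secfam} reduces these theorems to showing that certain linear maps have infinite rank. In Section \ref{secmod} we solve the corresponding problems for operators with constant coefficients, and in Section \ref{secmain} we transfer the answers to the operators above.

\medskip

Two lines of earlier work lead to these results. The first concerns zero modes, which arose in the stability of atoms in magnetic fields \cite{FLL,LY} and are the application named in \cite{E1}. Examples of every multiplicity were found in \cite{AMN,ES}, and Balinsky and Evans \cite{BE} showed that a generic field has no zero modes. The closest result to Theorem \ref{main3} is that of Elton \cite{E2}. For $n=3$ and the same space $\mathcal M$ he proved that $Z_k$ is a submanifold of codimension $k^2$ when $k\le2$, and is contained in one of codimension $2k-1$ when $k\ge3$. Theorem \ref{main3} gives the correct codimension for all $k$. On closed manifolds, generic minimality of the kernel was studied by Maier \cite{Ma}. For variations of the metric in dimensions 2 and 4, Ammann and Dahl \cite{AD} recently obtained a lower bound of 2 for the codimension of the non-minimal loci.

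The second line begins with Arnold's conjecture \cite{Ar} that multiple eigenvalues of differential operators split as those of symmetric matrices do. Uhlenbeck \cite{U} proved generic simplicity for second order scalar operators, and Colin de Verdi\`ere \cite{CV} showed that the conjecture has exceptions. We know of two cases in which the exceptions have been shown to have infinite codimension. Wendl \cite{W} did this for real Cauchy--Riemann operators on surfaces, in a stronger local form, as a key step in his proof of the super-rigidity conjecture. Greilhuber and Kepplinger \cite{GK} did it for the Laplace--Beltrami operator, with the metric as the parameter. Doan and Walpuski \cite{DW} developed the theory for general elliptic operators, taking Petri's condition as a hypothesis.

The strategy of differentiating a relation among solutions, and showing that the derivative has large rank, comes from \cite{W,GK}; the latter uses the Green function for this purpose. The additional step here is a choice of what to differentiate. We replace the given relation by the strongest relation which the same solutions happen to satisfy. For general systems the derivative is then so singular on the diagonal that ellipticity alone prevents cancellation.

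Some questions remain. We do not know whether $\Sigma$ is empty in Theorem \ref{main3} when $n=3$, and we do not treat the symmetric case with $n=2$. In Theorem \ref{main1} a complex system is regarded as a real one. The complex linear analogue is false for $\bar\partial$ on a line bundle, where the dimension of the kernel depends only on a point of the Jacobian.

\subsection{Notation}

The $L^2$ pairing is $(\cdot,\cdot)$, and $B_r$ is the open ball of radius $r$ about $0$. We write $\partial_\omega$ for a directional derivative and $\nabla^jf$ for the tensor of all derivatives of order $j$. An operator and its Schwartz kernel are denoted by the same letter. A smooth function \emph{vanishes to order $\kappa$} on a set if all its derivatives of order less than $\kappa$ vanish there. A dot denotes the derivative with respect to $V$ in a direction $W\in\cV$. A submanifold of codimension $N$ is a set given locally as the zero set of a smooth $\R^N$-valued map with surjective derivative.

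In setting (b) we fix a countable base of coordinate balls, each carrying orthonormal frames for the bundles and coordinates in which the density is Lebesgue measure. In setting (a) we use balls with rational centres and radii.

\section{Families of operators}\label{secfam}

\subsection{Local reduction}\label{secred}

Let $V_0\in Z_k$ and put $l=k-\Index L$. Choose $\phi_1,\dots,\phi_k\in C^\infty_0$ dual to a basis of $\Ker L_{V_0}$, and $\chi_1,\dots,\chi_l\in C^\infty_0$ dual to a basis of $\Ker L_{V_0}^t$. In the symmetric case take $\chi_j=\phi_j$. The map
\[
(u,c)\longmapsto\Bigl(L_Vu+\sum_jc_j\chi_j,\ (u,\phi_1),\dots,(u,\phi_k)\Bigr)
\]
is invertible for $V=V_0$, and hence for $V$ in a neighbourhood $\cU$ of $V_0$. It has index $0$ and its kernel does not depend on $s$, so the same $\cU$ serves for every $s$. Let $G$ be the block of the inverse which sends the first component to $u$.

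Inverting this map and its transpose gives functions $u_i$, $v_j$ and a matrix $F$ such that
\[
L_Vu_i=\sum_jF_{ji}\chi_j,\quad(u_i,\phi_{i'})=\delta_{ii'},\qquad
L_V^tv_j=\sum_iF_{ji}\phi_i,\quad(v_j,\chi_{j'})=\delta_{jj'}.
\]
These depend smoothly on $V\in\cU$, the functions doing so in each of the Sobolev norms. In the symmetric case $v_j=u_j$ and $F$ is symmetric. The kernel of $L_V$ consists of the sums $\sum_ih_iu_i$ with $Fh=0$, and similarly for $L_V^t$. Thus $Z_k\cap\cU=F^{-1}(0)$, and on this set the $u_i$ and $v_j$ are bases of the two kernels. Differentiation gives
\begin{equation}\label{dots}
\dot u_i=-GWu_i,\qquad\dot v_j=-G^tW^tv_j,\qquad\dot F_{ji}=(Wu_i,v_j).
\end{equation}
We also have
\begin{equation}\label{LG}
L_VGf=f-\sum_j(f,v_j)\chi_j.
\end{equation}
Since $G$ is defined on all compactly supported distributions, applying a properly supported parametrix of $L_V$ to \eqref{LG} shows that $G$ differs from this parametrix by an operator with smooth Schwartz kernel.

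Let $\cH$ be the space of $k\times l$ matrices, or of symmetric matrices in the symmetric case.

\begin{lem}\label{regular}
The regular elements form an open set, in which $Z_k$ is a submanifold of codimension $\dim\cH$.
\end{lem}

\begin{proof}
By \eqref{dots}, $V_0$ is regular iff $F$ is a submersion at $V_0$. In that case $F$ is a submersion nearby, so $F^{-1}(0)$ is a submanifold there. Restricting the forms $\dot F$ to $\Ker F\times\Ker F^T$ shows that nearby points are regular.
\end{proof}

For $H\in\cH$ and $V\in\cU$ set
\begin{equation}\label{defK}
K(x,y)=\sum_{i,j}H_{ij}\,u_i(x)v_j(y)^T.
\end{equation}
By \eqref{dots}, the corresponding operator satisfies
\begin{equation}\label{Kdot}
\dot K=-GWK-KWG.
\end{equation}
A point $V\in Z_k\cap\cU$ fails to be regular iff there is $H\ne0$ such that $\sum H_{ij}(Wu_i,v_j)=0$ for all $W\in\cV$. In the symmetric case this sum is unchanged when $W$ is replaced by $W^t$. So in both cases it vanishes for every $W$ of order less than $m$ with coefficients in $C^\infty_0$. It follows that
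\begin{equation}\label{petri}
\text{$K$ vanishes to order $m$ on the diagonal.}
\end{equation}

\subsection{Sets of infinite codimension}

By a \emph{test} on $\cU$ we mean a smooth map $\Phi$ from $\cU$ to the space of linear maps from a finite dimensional space $\mathcal E$ into a Banach space. We say that $\Phi$ \emph{detects $V$ with rank $N$} if there is $h\in\Ker\Phi(V)$ for which the linear map $W\mapsto\dot\Phi(V)h$ has rank at least $N$.

\begin{lem}\label{tests}
The set of points which $\Phi$ detects with rank $N+\dim\mathcal E$ can be covered by countably many submanifolds of codimension $N$.
\end{lem}

\begin{proof}
Divide this set into pieces according to the rank $r$ of $\Phi(V)$. Let $V_1$ lie in such a piece, with $h$ as in the definition. Choose a continuous linear map $\pi$ into $\R^r$ for which $\pi\Phi(V_1)$ is onto. Near $V_1$ the spaces $\Ker\pi\Phi(V)$ form a smooth bundle, so there is a smooth section $h(V)$ with $h(V_1)=h$.

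If $\Phi(V)$ has rank $r$ then $\Ker\Phi(V)=\Ker\pi\Phi(V)$. Hence $f(V)=\Phi(V)h(V)$ vanishes on our piece near $V_1$. The derivative of $f$ at $V_1$ differs from $W\mapsto\dot\Phi(V_1)h$ by a map of rank at most $r$, so it has rank at least $N$. Composing $f$ with $N$ suitable functionals gives a submersion near $V_1$ which vanishes on the piece. Since $\cV$ is separable and metrizable, countably many such neighbourhoods cover the piece.
\end{proof}

Each $Z_k$ is covered by countably many of the sets $\cU$. To prove that a set $S$ has infinite codimension it therefore suffices to give, for each $\cU$, a countable family of tests, with $\dim\mathcal E$ fixed, such that every point of $S\cap Z_k\cap\cU$ is detected with arbitrarily large rank by members of the family.

\subsection{Behaviour near the diagonal}

\begin{lem}\label{jets}
Let $E$ be a finite dimensional space of smooth functions, no non-zero element of which vanishes on a non-empty open set. Then the points at which some finite jet is injective on $E$ form a dense open set.
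\end{lem}

\begin{proof}
Openness is clear. Let $E_j(x)$ consist of the elements of $E$ whose derivatives of order at most $j$ vanish at $x$. Given an open set $O$, choose $x_0\in O$ and $j$ so as to minimise $\dim E_j(x_0)$. For $x$ near $x_0$ the spaces $E_j(x)=E_{j+1}(x)$ have this same dimension, so they form a smooth bundle.

Let $x\mapsto f_x$ be a section. Differentiating $(\partial^\alpha f_x)(x)=0$ for $\abs\alpha\le j$, and using $f_x\in E_{j+1}(x)$, shows that the derivatives of the section again lie in $E_j(x)$. Thus $E_j(x)$ is constant near $x_0$. Its elements vanish near $x_0$, so it is zero.
\end{proof}

Let $R$ be a classical pseudo-differential operator of order $\mu$ on an open subset of $\R^n$. We say that $R$ is \emph{modelled at $x_0$} on a tempered distribution $R_0(\zeta)$ if the Fourier transform of $R_0$ agrees, away from the origin, with the symbol of degree $\mu$ of $R$ at $x_0$.

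\begin{lem}\label{psido}
Suppose $R$ is modelled at $x_0$ on $R_0$.
\begin{itemize}
\item[\emph{(i)}] The Schwartz kernel $R(z,x)$ is modelled on $R_0(-\zeta)$. Let $f(x,z)$ be smooth and vanish to order $j$ on the diagonal, and let $f_0(x-z)$ be its Taylor term of degree $j$ at $(x_0,x_0)$. Then $f(x,z)R(x,z)$ defines an operator of order $\mu-j$ which is modelled on $f_0R_0$.
\item[\emph{(ii)}] If $\mu\ge0$ then $R(x,z)=R_0(x-z)+o(\abs{x-z}^{-n-\mu})$ as $x,z\to x_0$ with $x\ne z$.
\item[\emph{(iii)}] If $R$ has finite rank as a map $C^\infty_0(O_2)\to C^\infty(O_1)$, then $R(x,z)$ agrees on $O_1\times O_2$ with an everywhere smooth function. In particular, if $x_0\in O_1\cap O_2$ then $R_0$ is a polynomial.
\end{itemize}
\end{lem}

\begin{proof}
Parts (i) and (ii) are standard; see \cite[Sections 18.1 and 18.2]{H}. For (iii) choose $f_i\in C^\infty_0(O_2)$ whose images form a basis of the range, and choose a dual system $g_i\in C^\infty_0(O_1)$. On $O_1\times O_2$ the Schwartz kernel is $\sum_i(Rf_i)(x)\,(R^tg_i)(z)^T$, which is smooth everywhere. If $x_0\in O_1\cap O_2$ the symbol at $x_0$ therefore vanishes, and the Fourier transform of $R_0$ is supported at the origin.
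\end{proof}

\section{Model problems}\label{secmod}

\subsection{Elliptic systems with constant coefficients}

Let $p(\partial)$ be a real homogeneous elliptic system of order $m$ with constant coefficients. It has a real, tempered, locally integrable fundamental solution $G_0$ with the following properties (apply the cofactor matrix to the solution for $\det p$ given in \cite[Theorem 7.1.20]{H}).
\begin{itemize}
\item $G_0$ is real analytic on $\R^n\setminus0$.
\item For $j>m-n$, $\nabla^jG_0$ is homogeneous of degree $m-n-j$.
\item If $n$ is odd then $G_0$ is homogeneous and $G_0(-\zeta)=(-1)^mG_0(\zeta)$.
\end{itemize}
If $r<m$ and $\omega,e$ are non-zero vectors, then $\partial_\omega^rG_0e$ is locally integrable and $p(\partial)$ maps it to $e\,\partial_\omega^r\delta$. Hence
\begin{equation}\label{nonpoly}
\text{$\partial_\omega^rG_0e$ does not agree with a polynomial on $\R^n\setminus0$.}
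\end{equation}

For $j\ge m$ let $\mathcal S_j$ be the space of tensors $\nabla^jf$, where $f$ is a vector or matrix valued homogeneous polynomial of degree $j$ with $p(\partial)f=0$. If $f$ is any smooth solution then $\nabla^jf(\zeta)\in\mathcal S_j$ at each point.

\begin{lem}\label{indep}
\emph{(i)} No non-zero element of $\mathcal S_j$ has the form $\nu\otimes y$ with $\nu\in\R^n$.

\emph{(ii)} Let $g$ and $q$ be real solutions of $p(\partial)f=0$ on $\R^n\setminus0$ and let $j\ge m-1$. Suppose $\nabla^jg$ and $\nabla^jq$ are homogeneous of different degrees and neither is identically zero. Then they are linearly independent at each point of a dense open set.
\end{lem}

\begin{proof}
(i) If $\nabla^jf=\nu\otimes y$ with $\nu\ne0$, then $\partial_\omega f=0$ for all $\omega\perp\nu$. So $f=(\nu\cdot\zeta)^jf_0$, and the equation gives $p(\nu)f_0=0$. Ellipticity forces $f_0=0$.

(ii) Otherwise analyticity gives $\nabla^jq=\lambda\nabla^jg$ on an open cone where neither side vanishes. The real function $\lambda$ is homogeneous of non-zero degree, so $\nabla\lambda\ne0$. Then
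\[
\nabla^{j+1}q-\lambda\nabla^{j+1}g=\nabla\lambda\otimes\nabla^jg
\]
is a non-zero element of $\mathcal S_{j+1}$, contradicting (i).
\end{proof}

Let $P\ne0$ be a real matrix valued homogeneous polynomial of degree $\kappa\ge m$ with $p(\partial)P=0$. For vectors $\omega,e_1,e_2$ and integers $r_1,r_2\ge0$ set
\begin{multline}\label{T0}
T_0(\zeta)=\bigl(\nabla^{\kappa-1}\partial_\omega^{r_2}G_0\bigr)(\zeta)e_2\otimes e_1^T\bigl(\partial_\omega^{r_1}P\bigr)(-\zeta)\\
+\bigl(\nabla^{\kappa-1}\partial_\omega^{r_2}P\bigr)(\zeta)e_2\otimes e_1^T\bigl(\partial_\omega^{r_1}G_0\bigr)(-\zeta).
\end{multline}

\begin{prop}\label{model1}
We can arrange that $T_0$ is not a polynomial, with
\begin{itemize}
\item[\emph{(i)}] $e_1=e_2$ and $r_1=r_2=\lfloor(m-1)/2\rfloor$ if $n\ge3$;
\item[\emph{(ii)}] $r_1=m-1$ and $r_2=0$ if $n=2$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Put $r=\lfloor(m-1)/2\rfloor$ and choose non-zero $\omega$ and $e$ with $b:=e^T\partial_\omega^rP\not\equiv0$. Write
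\[
a=\nabla^{\kappa-1}\partial_\omega^rG_0e,\qquad c=\nabla^{\kappa-1}\partial_\omega^rPe,\qquad d=e^T\partial_\omega^rG_0,
\]
so that $T_0(\zeta)=a(\zeta)\otimes b(-\zeta)+c(\zeta)\otimes d(-\zeta)$. The tensor $a$ is homogeneous of negative degree, and $a\not\equiv0$ by \eqref{nonpoly}. If $r\ge2$ then $c=0$. If $r\le1$ then $c$ has degree $1-r$, and $d$ is homogeneous because either $n$ is odd or $m-r\le3<n$.

Thus $T_0$ is homogeneous of degree $m-2r+1-n$. This is negative unless $n=3$ and $m$ is even; in that case it is zero and $T_0$ is an odd function. So if $T_0$ is a polynomial it vanishes. If $c\equiv0$ this contradicts the analyticity of $a$ and $b$. If $c\not\equiv0$ then Lemma \ref{indep}(ii) forces $b\equiv0$, which is again a contradiction.

(ii) Put $a=\nabla^{\kappa-1}G_0$, $b=\nabla^{m-1}P$, $c=\nabla^{\kappa-1}P$ and $d=\nabla^{m-1}G_0$. These are homogeneous of degrees $m-\kappa-1$, $\kappa-m+1$, $1$ and $-1$. Suppose every choice of $\omega,e_1,e_2$ gives a polynomial. Then
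\[
a(\zeta)\otimes b(-\zeta)+c(\zeta)\otimes d(-\zeta)
\]
is a polynomial of degree $0$, that is, a constant tensor. By Lemma \ref{indep}(ii), applied to both pairs, this tensor has rank two. Consequently $b(\zeta)$ and $d(\zeta)$ form a basis of one fixed plane $Y$ for every $\zeta\ne0$. In particular $b$ and $d$ have the same winding number about the origin of $Y$.

By Lemma \ref{indep}(i) the determinant has no non-trivial zero on the linear space $\mathcal S_m\cap\operatorname{Hom}(\R^2,Y)$, so it is a definite quadratic form there. The derivatives $\nabla b$ and $\nabla d$ lie in this space, and they are non-zero by Euler's identity. Hence their determinants have the same sign. However a map $f$ which is homogeneous of degree $\tau$ satisfies
\[
\det\nabla f=\tau\det(f,\partial_\theta f)
\]
on the unit circle. The degrees of $b$ and $d$ have opposite signs, so $b$ and $d$ wind strictly in opposite directions. This is a contradiction.
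\end{proof}

\subsection{The free Dirac operator}

The operator $D_0$ has the fundamental solution $G_0(\zeta)=i\,\abs{S^{n-1}}^{-1}\gamma(\zeta)\abs\zeta^{-n}$, which satisfies $G_0(\zeta)^*=G_0(-\zeta)$. For $J\subset\{1,\dots,n\}$ let $\gamma_J$ be the ordered product of the $\gamma_a$ with $a\in J$.

\begin{prop}\label{model2}
Suppose $n\ge3$. Let $P\ne0$ be a matrix valued homogeneous polynomial of degree $\kappa$ with $\sum_a\gamma_a\partial_aP=0$, and set
\[
T_b(\zeta)=G_0(\zeta)\gamma_bP(-\zeta)+P(\zeta)\gamma_bG_0(-\zeta),\qquad b=1,\dots,n.
\]
\begin{itemize}
\item[\emph{(i)}] If $\kappa\ge1$ then some $T_b$ is not a polynomial.
\item[\emph{(ii)}] If $\kappa=0$ and $\tr(\gamma_J\gamma_a\gamma_bP)\ne0$ for some distinct $a,b\notin J$, then $\tr(\gamma_JT_b)$ is not a polynomial.
\end{itemize}
\end{prop}

\begin{proof}
(i) Up to a non-zero constant $T_b=\abs\zeta^{-n}N_b$, where
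\[
N_b=\gamma(\zeta)\gamma_bP-(-1)^\kappa P\gamma_b\gamma(\zeta).
\]
Suppose every $T_b$ is a polynomial. If $n$ is odd then $N_b=0$, since $\abs\zeta^n$ is not a rational function. If $n$ is even then $N_b$ is divisible by $\abs\zeta^4$. As $P$ is harmonic we have $\Delta^2N_b=0$, and the expansion in spherical harmonics again gives $N_b=0$.

The Clifford relations, the equation for $P$ and Euler's identity give
\[
\sum_a\gamma_a\partial_a\bigl(\gamma(\zeta)\gamma_bP\bigr)=(n+2\kappa)\gamma_bP-2\gamma(\zeta)\partial_bP,
\qquad
\sum_b\gamma_b\gamma(\zeta)\partial_bP=2\kappa P.
\]
Applying $\sum_{a,b}\gamma_b\gamma_a\partial_a$ to the identities $N_b=0$ therefore yields
\[
\bigl(n^2+2\kappa(n-2)\bigr)P=(-1)^\kappa\sum_{a,b}\gamma_b\gamma_aP\gamma_b\gamma_a.
\]
The $\gamma_a$ are unitary, so the right hand side has norm at most $n^2\norm P$ at each point. Since $\kappa(n-2)>0$ we get $P=0$, a contradiction.

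(ii) The function $\tr(\gamma_JT_b)$ is homogeneous of degree $1-n$. At the $a$th unit vector it is a non-zero multiple of $\tr\bigl((\gamma_J\gamma_a\gamma_b+\gamma_a\gamma_b\gamma_J)P\bigr)=2\tr(\gamma_J\gamma_a\gamma_bP)$.
\end{proof}

\section{Main results}\label{secmain}

\subsection{General elliptic systems}

Given $x_0\in M$, let $p(\partial)$ be the leading part of $L$ with its coefficients frozen at $x_0$. By Section \ref{secred}, $G$ is modelled at $x_0$ on the fundamental solution $G_0$ of $p(\partial)$.

\begin{proof}[Proof of Theorem \ref{main2}]
It suffices to consider $\Ker L_V$, the argument for $\Ker L_V^t$ being identical. We use the tests
\[
\Phi(V)h=\sum_ih_iu_i\big|_O\in L^1(O),
\]
where $O$ is a finite union of balls from our base.

Suppose $V\in Z_k\cap\cU$ and $u=\sum_ih_iu_i\ne0$ vanishes on an open set. Put $O_1=M\setminus\supp u$ and $O_2=\{u\ne0\}$. Every element of $C^\infty_0(O_2)$ equals $Wu$ for some $W\in\cV$ of order zero, even in the symmetric case. In view of \eqref{dots} and Lemma \ref{tests}, it is enough to show that $G:C^\infty_0(O_2)\to C^\infty(O_1)$ has infinite rank; suitable sets $O\subset O_1$ then detect $V$ with arbitrarily large rank.

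Since $M$ is connected, the closures of $O_1$ and $O_2$ have a common point $x_0$. Choose $x_\nu\in O_1$ and $z_\nu\in O_2$ tending to $x_0$, such that the direction of $x_\nu-z_\nu$ converges to a unit vector $\omega$. By \eqref{nonpoly} and analyticity, $\nabla^jG_0(\omega)\ne0$ for some $j\ge m$. Lemma \ref{psido}(ii) gives $\abs{\nabla_x^jG(x_\nu,z_\nu)}\to\infty$. By Lemma \ref{psido}(iii) the rank cannot be finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{regular} we need only show that $\Sigma$ has infinite codimension. By Theorem \ref{main2} we may restrict attention to those $V$ for which no non-zero element of either kernel vanishes on an open set. With $K$ as in \eqref{defK}, we use the tests
\[
\Phi(V)H=\nabla_x^{\kappa-1}K(x,y)\big|_{y=x\in O}\in L^1(O),
\]
where $\kappa\ge m$ and $O$ is a ball from our base.

Let $V\in\Sigma\cap Z_k\cap\cU$ be as above, and choose $H\ne0$ for which \eqref{petri} holds. By Lemma \ref{jets} there is a point at which a finite jet is injective on both kernels. The tensor product of two injective maps is injective, so some derivative of $K$ is non-zero at the corresponding point of the diagonal. Let $\kappa\ge m$ be the largest integer such that $K$ vanishes to order $\kappa$ on the whole diagonal. Choose $x_0$ at which the Taylor term $P(x-y)$ of degree $\kappa$ is non-zero, and choose a ball $O\ni x_0$. Then $\Phi(V)H=0$. The terms of lowest degree in the equation $L_VK(\cdot,y)=0$ give $p(\partial)P=0$.

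Take $\omega,e_1,e_2,r_1,r_2$ from Proposition \ref{model1}. For $w\in C^\infty_0(O)$ set
\[
W=\partial_\omega^{r_2}\circ w\,e_2e_1^T\circ\partial_\omega^{r_1}.
\]
This has order less than $m$, and it is symmetric when $n\ge3$; hence $W\in\cV$. By \eqref{Kdot} the map $w\mapsto-\dot\Phi(V)H$ has Schwartz kernel
\begin{multline*}
T(x,z)=\bigl(\nabla^{\kappa-1}G\,\partial_\omega^{r_2}\bigr)(x,z)\,e_2\otimes e_1^T\bigl(\partial_\omega^{r_1}K\bigr)(z,x)\\
+\bigl(\nabla^{\kappa-1}K\,\partial_\omega^{r_2}\bigr)(x,z)\,e_2\otimes e_1^T\bigl(\partial_\omega^{r_1}G\bigr)(z,x),
\end{multline*}
where each bracket is the Schwartz kernel of the composition shown.

In the first term an operator of order $\kappa-1+r_2-m$ is multiplied by a smooth function vanishing to order $\kappa-r_1$ on the diagonal. In the second an operator of order $r_1-m$ is multiplied by one vanishing to order $\max(1-r_2,0)$. By Lemma \ref{psido}(i), $T$ is a pseudo-differential operator of order $r_1+r_2-1-m$, modelled at $x_0$ on the distribution $T_0$ of \eqref{T0}. (If $r_2\ge2$ the second term of $T$ has lower order, and the second term of $T_0$ is zero.) Since $T_0$ is not a polynomial, Lemma \ref{psido}(iii) shows that $T$ has infinite rank. Lemma \ref{tests} finishes the proof.
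\end{proof}

\subsection{Magnetic potentials}

Suppose $n\ge3$. A homogeneous first order elliptic system with constant coefficients defines a Fredholm map $H^1_{\beta-1}\to H^0_\beta$ of index $0$ whenever $1<\beta+n/2<n$; see \cite{LM} and \cite[Section 4.7]{E1}. Multiplication by $A\in\mathcal M$ is compact between these spaces. Thus $D_A$ has index $0$ for $0\le\beta\le1$, and so do its chiral parts when $n$ is even.

As $\beta$ increases the kernel decreases and the annihilator of the range increases. Their dimensions are equal, so both are constant. For $\beta=0$ the annihilator is the space of zero modes, and for $\beta=1$ the kernel is contained in that space. Hence both are equal to the space of zero modes.

We take $\beta=1/2$, for which $D_A$ is symmetric on its domain. The construction in Section \ref{secred} now applies with $s=0$, complex scalars and $\chi_j=\phi_j$. We write $\psi_i$ for $u_i$. The matrix $F$ is Hermitian, and $G:H^0_{1/2}\to H^1_{-1/2}$ is bounded and satisfies \eqref{LG} with the Hermitian pairing.

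For odd $n$ let $\cH$ be the space of Hermitian $k\times k$ matrices. For even $n$ choose each $\phi_j$ to have a definite chirality. Then $\psi_j$ has the same chirality and $F$ reverses chirality, and we let $\cH$ consist of the Hermitian matrices with this property. The real dimension of $\cH$ is $k^2$ or $k^2/2$ respectively.

Call $A\in Z_k\cap\cU$ regular if $F:\cU\to\cH$ is a submersion at $A$, and let $\Sigma$ be the set of potentials which are not regular. Lemma \ref{regular} holds with the same proof. If $A\in\Sigma$ there is a non-zero $H\in\cH$ such that $K(x,y)=\sum H_{ij}\psi_i(x)\psi_j(y)^*$ satisfies
\begin{equation}\label{current}
\tr\bigl(\gamma_aK(x,x)\bigr)=0\quad\text{for all $x$ and $a$.}
\end{equation}
Zero modes lie in $W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$, so $K$ is continuous. When $A$ is varied in a direction $w\in C^\infty_0(\R^n,\R^n)$, the derivative of $K(x,x)$ is
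\[
Tw=\sum_{i,j}H_{ij}\Bigl(\bigl(G\gamma(w)\psi_i\bigr)\psi_j^*+\psi_i\bigl(G\gamma(w)\psi_j\bigr)^*\Bigr).
\]
As $A$ is only continuous, $K$ need not have a Taylor expansion. We use a rescaling argument instead, which requires the following bound.

\begin{lem}\label{lower}
Given $A\in\mathcal M$ and $x_0\in\R^n$, there are $c,\tau>0$ such that $\norm\psi_{L^2(x_0+B_\epsilon)}\ge c\,\epsilon^\tau\norm\psi_{L^2}$ for all zero modes $\psi$ and all small $\epsilon$.
\end{lem}

\begin{proof}
Take $x_0=0$. In polar coordinates $r\abs{D_0\psi}=\abs{(r\partial_r-B)\psi}$, where $B$ is a self-adjoint operator on $S^{n-1}$. Its eigenvalues are degrees of homogeneous harmonic functions, so they are integers. The Mellin transform therefore gives
\[
\norm{r^{-\tau}\psi}_{L^2}\le2\norm{r^{1-\tau}D_0\psi}_{L^2}
\]
if $\psi\in H^1$ has compact support in $\R^n\setminus0$ and $\tau-(n+1)/2\in\Z$. We consider only positive $\tau$ of this form.

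Put $\rho=(4\norm A_{L^\infty}+1)^{-1}$. Apply the estimate to a zero mode multiplied by a cut-off supported in $\epsilon/2<r<\rho$. The term containing $A$ can be absorbed, leaving
\begin{equation}\label{carl}
\norm{r^{-\tau}\psi}_{L^2(\epsilon<r<\rho/2)}\le C_\tau\,\epsilon^{-\tau}\norm\psi_{L^2(B_\epsilon)}+C(\rho/2)^{-\tau}\norm\psi_{L^2},
\end{equation}
where $C$ does not depend on $\tau$.

Suppose $r^{-\tau}\psi\in L^2$ for all $\tau$. Letting $\epsilon\to0$ and then $\tau\to\infty$ gives $\psi=0$ on $B_{\rho/2}$. Since $\rho$ does not depend on the centre, it follows that $\psi=0$. The space of zero modes is finite dimensional, so there is one $\tau$ for which $r^{-\tau}\psi\in L^2$ implies $\psi=0$.

If the lemma failed for this $\tau$, there would be normalised zero modes $\psi_\nu\to\psi$ and numbers $\epsilon_\nu\to0$ with $\epsilon_\nu^{-\tau}\norm{\psi_\nu}_{L^2(B_{\epsilon_\nu})}\to0$. Then \eqref{carl} would give $r^{-\tau}\psi\in L^2$, a contradiction.
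\end{proof}

\begin{lem}\label{blowup}
Let $A\in Z_k\cap\cU$, $0\ne H\in\cH$ and $x_0\in\R^n$. There are $\epsilon_\nu\to0$ and $c_\nu>0$ such that $c_\nu K(x_0+\epsilon_\nu x,x_0+\epsilon_\nu y)$ converges uniformly on $B_1\times B_1$ to a real analytic function $K_0\not\equiv0$ with $D_0K_0(\cdot,y)=0$. For $w\in C^\infty_0(B_1,\R^n)$ set
\[
T^0w(x)=\int\Bigl(G_0(x-z)\gamma(w(z))K_0(z,x)+K_0(x,z)\gamma(w(z))G_0(z-x)\Bigr)\,dz.
\]
If $\ell$ is a linear map on matrices and $\ell\circ T^0$ has infinite rank on $B_1$, then $\ell\circ T$ has infinite rank on $x_0+B_1$.
\end{lem}

\begin{proof}
Take $x_0=0$ and let $N(\epsilon)$ be the norm of $K$ in $L^2(B_\epsilon\times B_\epsilon)$. Applying Lemma \ref{lower} in each variable gives $N(\epsilon)\ge c\,\epsilon^{2\tau}$. Hence there is a sequence $\epsilon_\nu\to0$ with $N(2\epsilon_\nu)\le CN(\epsilon_\nu)$.

Choose $c_\nu$ so that the rescaled kernel has norm $1$ in $L^2(B_2\times B_2)$. By the spectral theorem it can be written as $\sum_{i=1}^kh_{i\nu}\varphi_{i\nu}(x)\varphi_{i\nu}(y)^*$, where $\sum_ih_{i\nu}^2=1$ and the $\varphi_{i\nu}$ are rescaled zero modes, orthonormal in $L^2(B_2)$. The rescaled potentials $\epsilon_\nu A(\epsilon_\nu\,\cdot\,)$ tend to $0$ uniformly. By interior estimates we can pass to a subsequence along which $h_{i\nu}\to h_i$ and $\varphi_{i\nu}\to\varphi_i$ locally uniformly in $B_2$, with $D_0\varphi_i=0$. The limit $K_0=\sum_ih_i\varphi_i(x)\varphi_i(y)^*$ has norm at least $1/C$ in $L^2(B_1\times B_1)$.

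\begin{claim}[Claim: Suppose $f_\nu\to f$ in $L^2$, with supports in $B_1$, and let $\theta_\nu$ be the function $G(\epsilon_\nu^{-1}f_\nu(\cdot/\epsilon_\nu))$ evaluated at $\epsilon_\nu x$. Then $\theta_\nu\to G_0*f$ in $L^2(B_1)$.]
The boundedness of $G$ and scaling show that $\nabla\theta_\nu$ is bounded in $L^2$. So $\theta_\nu$ is bounded in $L^{2n/(n-2)}$ and precompact in $L^2_{\mathrm{loc}}$. After rescaling \eqref{LG}, the potential and the finite rank term tend to zero. Thus any limit $\theta$ satisfies $D_0\theta=f$. By Liouville's theorem $\theta=G_0*f$, proving the claim.
\end{claim}

Put $w_\nu=\epsilon_\nu^{-1}w(\cdot/\epsilon_\nu)$. Applying the claim to $f_\nu=\gamma(w)\varphi_{i\nu}$ gives $c_\nu(Tw_\nu)(\epsilon_\nu\,\cdot\,)\to T^0w$ in $L^1(B_1)$. A pointwise limit of linear maps of rank at most $N$ has rank at most $N$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
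We use the tests which send $H$ to $K(x,x)$, or to $\tr(\gamma_JK(x,x))$, regarded as an element of $L^1(B_R)$ with $R\in\N$. Let $A\in\Sigma\cap Z_k\cap\cU$ and choose $H\ne0$ satisfying \eqref{current}. By Lemma \ref{tests} it suffices to show that one of these tests detects $A$ with infinite rank.

\begin{claim}[Case (i): $K(x,x)\equiv0$.]
Apply Lemma \ref{blowup} at any point. The function $K_0$ is analytic, not identically zero, and vanishes on the diagonal. Let $\kappa\ge1$ be its exact order of vanishing there, and let $P(x-y)\ne0$ be its Taylor term of degree $\kappa$ at some point $(x_1,x_1)$. Then $\sum_a\gamma_a\partial_aP=0$. By Lemma \ref{psido}(i), the action of $T^0$ on the $b$th component of $w$ is modelled at $x_1$ on $T_b$. Proposition \ref{model2}(i) and Lemma \ref{psido}(iii) show that $T^0$ has infinite rank. The same is then true of $T$, so the test $K(x,x)$ detects $A$.
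\end{claim}

\begin{claim}[Case (ii): $K(x,x)\not\equiv0$.]
The products $\gamma_I$ with $\abs I$ odd span all matrices when $n$ is odd, and all matrices which reverse chirality when $n$ is even. In either case $K(x,x)$ lies in their span. We can therefore choose $I$, with $\abs I$ odd and minimal, such that $\tr(\gamma_IK(x_0,x_0))\ne0$ for some $x_0$. By \eqref{current} we have $\abs I\ge3$.

Write $I=J\cup\{a,b\}$ with $\abs J=\abs I-2$. Minimality gives $\tr(\gamma_JK(x,x))\equiv0$. Apply Lemma \ref{blowup} at $x_0$. By continuity $K_0$ is a constant positive multiple of $K(x_0,x_0)$. Proposition \ref{model2}(ii) and Lemma \ref{psido}(iii) show that $\tr(\gamma_JT^0)$ has infinite rank. So the test $\tr(\gamma_JK(x,x))$ detects $A$.
\end{claim}

Finally let $n=3$ and $k\ge1$. By \cite{AMN,ES} there is a multiple of the Loss--Yau potential, which is $O(\abs x^{-2})$, whose zero modes are exactly the functions $(f\circ\vartheta)\chi$. Here $\vartheta:\R^3\to S^3\subset\C^2$ is inverse stereographic projection, $\chi$ is a fixed nowhere vanishing spinor, and $f$ runs over the homogeneous holomorphic polynomials of degree $k-1$.

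The vector with components $\chi^*\gamma_a\chi$ has length $\abs\chi^2$. For a basis $f_i$ of these polynomials, \eqref{current} thus says that $\sum H_{ij}f_i\overline{f_j}=0$ on $S^3$. By homogeneity this holds on $\C^2$, and so $H=0$. Hence this potential lies in $Z_k\setminus\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Fix one connection and let $\cV$ be the space of smooth real $1$-forms. The reduction above applies, with $\dim\cH=k^2$ or $2k_+k_-$, and a non-regular connection gives a smooth $K\ne0$ satisfying \eqref{current}. We use the same tests on the balls of our base, with the $\gamma_a$ defined by a fixed orthonormal tangent frame on each ball.

Now $G$ is a pseudo-differential operator, so no rescaling is needed. Dirac operators have the unique continuation property, and Lemma \ref{jets} shows that $K$ vanishes on the diagonal to a finite exact order $\kappa$. In linear coordinates adapted to the frame at a point $x_0$, the components of $T$ are modelled on the distributions $T_b$ formed from the Taylor term of degree $\kappa$ of $K$ at $(x_0,x_0)$. If $\kappa\ge1$, Case (i) applies with $K$ in place of $K_0$. If $\kappa=0$, Case (ii) applies on any ball where $K(x,x)\not\equiv0$.
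\end{proof}

\subsection{Generic families}

\begin{proof}[Proof of Corollary \ref{families}]
Cover $\Sigma$ by countably many submanifolds of codimension $d+2$. These, together with the sets $Z_k\setminus\Sigma$, are countable unions of closed sets $C$, each contained in the zero set of a single submersion $f$.

Fix $C$ and a compact set $\mathcal T_0\subset\mathcal T$. The families $t\mapsto V_t$ which are transverse to $f^{-1}(0)$ at all $t\in\mathcal T_0$ with $V_t\in C$ form an open set. This set is also dense. Indeed, compactness gives finitely many $W_i\in\cV$ such that $(t,c)\mapsto f(V_t+\sum_ic_iW_i)$ is a submersion near the points in question, and Sard's theorem provides arbitrarily small suitable values of $c$. Baire's theorem now gives the first statement.

For (i), transversality excludes $Z_k$ when $k^2>d$. When $k^2\le d$ there is a family meeting the non-empty manifold $Z_k\setminus\Sigma$ transversally, and such an intersection survives small perturbations. For (ii), apply the same argument to the maps $(t,\lambda)\mapsto V_t-\lambda$ on $\mathcal T\times\R$.
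\end{proof}

\end{document}
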